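# The isomorphism problems for finitely presented metabelian groups and for smooth affine varieties are undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that no algorithm decides isomorphism of finitely presented metabelian groups. The same holds for finitely generated commutative rings, and for smooth affine varieties over $\overline{\mathbb Q}$, even complements of hypersurfaces in a fixed affine space. All three results come from a finitely generated domain over which freeness of projective modules is undecidable.

## 1. Introduction

### Previous results

Finitely generated metabelian groups have decidable word, conjugacy and subgroup membership problems; see Baumslag–Cannonito–Robinson [3]. The isomorphism problem for finitely presented metabelian groups is Problem (M1) in the list of Baumslag–Myasnikov–Shpilrain [6].

Isomorphism is decidable for virtually polycyclic groups (Segal [18]). Groves–Miller [8] recognise free metabelian groups, and Baumslag–Mikhailov–Orr [5] treat some residually nilpotent metabelian groups. Jayadevan [9] recently showed that finite presentations of metabelian groups are recursively enumerable. Undecidability was known for soluble groups of derived length 7 (Kirkinskii–Remeslennikov [11]) and for finitely presented soluble groups of derived length 3 (Baumslag–Gildenhuys–Strebel [4]).

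The isomorphism problems for varieties over $\overline{\mathbb Q}$ and for finitely generated commutative rings are recorded as open by Poonen [16, §§12–13]. Yasuda [21] gave algorithms for several classes of varieties. Kanel-Belov–Chilikov [10] proved that embeddability of varieties is undecidable.

To my knowledge all three isomorphism problems have remained open.

### New results

Fix a recursively enumerable set $H\subseteq\mathbb N$. Taking $H$ non-recursive turns each theorem below into an undecidability statement.

**Theorem A.** There are a finitely presented metabelian group $G_*$ and a computable sequence of finite presentations of metabelian groups $G_n$ such that
$$G_n\cong G_*\iff n\in H.$$
All these groups embed in the affine group $\mathbb R\rtimes\mathbb R_{>0}$, and they all have the same finite quotients.

The presentations are ordinary group presentations.

**Theorem B.** There are an integer $N$, a nonzero polynomial $F_*\in\mathbb Z[X]=\mathbb Z[X_1,\dots,X_N]$, and a computable sequence of nonzero $F_n\in\mathbb Z[X]$ with the following properties.

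1. If $n\in H$, then $\mathbb Z[X][1/F_n]\cong\mathbb Z[X][1/F_*]$.
2. If $n\notin H$, the varieties $\mathbb A^N\setminus\{F_n=0\}$ and $\mathbb A^N\setminus\{F_*=0\}$ are not isomorphic over any field of characteristic zero.

**Theorem C.** There are a finitely generated commutative domain $R$, an integer $r$, and a computable sequence of idempotent $2r\times 2r$ matrices over $R$ whose images $M_n$ have rank $r$ and satisfy the following.

1. If $n\in H$, then $M_n$ is free.
2. If $n\notin H$, then $M_n\otimes\mathbb C$ is not stably free over $R\otimes\mathbb C$.

**Corollary D.** For some $d$ and $k$, isomorphism of finitely presented $\mathbb Z[X_0,\dots,X_d]$-modules is undecidable, and so is conjugacy in $\mathrm{GL}_k(\mathbb Z[X_0,\dots,X_d])$. The same holds with $\mathbb Q$ in place of $\mathbb Z$.

### Method and credit

Our method resembles an idea of Andrew–Hughes–Valiunas [1, §4]. They reduce automorphisms of metabelian groups to module automorphisms, and then use a nilpotent thickening to make the problem additive. A determinant with values in
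$$(Z[X]/(X^2))^\times\cong Z^\times\times(Z,+)$$
detects the additive group of a finitely generated ring $Z$, and this group need not be finitely generated.

We use a similar mechanism one degree higher, with $K_2$ and $\operatorname{dlog}$ in the roles of $K_1$ and the determinant. The additive group that appears is then the cokernel of a differential operator, and it can simulate a counter machine (§§3–4). Two applications of Milnor patching [13] move the resulting elements from $K_2$ to $K_0$ (§5). Sections 6 and 7 convert the modules into groups and varieties.

Simulating Minsky machines in algebra is a standard technique; Umirbaev [19] uses it in differential algebra. The nonzero nilpotent with zero differential in §4 is a variant of examples of Reiffen [17] and Gabber (see [15]). Inverting polynomials to obtain finite presentability is a device of Baumslag and Remeslennikov; see [2].

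## 2. Conventions and quoted results

Rings are commutative, and a subscript $\mathbb C$ means $\otimes_{\mathbb Z}\mathbb C$. Put
$$h(X)=(1+X)(1+X+X^2),\qquad \mathbb Z\{X_1,\dots,X_k\}=\mathbb Z[X_1,\dots,X_k]\Big[1\Big/\prod_i h(X_i)\Big],$$
and define $\mathbb C\{X_1,\dots,X_k\}$ likewise. Note that $h(0)=1$ and $h(1)\ne0$.

A finite amount of data depending only on $H$ is built into our algorithms. We do not need to compute those data.

We use the following standard facts, for which see [13, 20]. We write $K_2$ additively.

**(K1)** $K_2(O)$ is the kernel of the map from the Steinberg group $\mathrm{St}(O)$ onto the stable elementary group $E(O)$, and $K_1(O)=\mathrm{GL}(O)/E(O)$. The kernel of $\mathrm{St}(O)\to\mathrm{St}(O/I)$ is the normal closure of the generators $x_{ij}(a)$ with $a\in I$. For a field, $K_2$ is generated by the bimultiplicative Steinberg symbols $\{f,g\}$.

**(K2)** If $1-ab$ is a unit, there is a natural Dennis–Stein symbol $\langle a,b\rangle\in K_2(O)$. It is an explicit word in the generators $x_{12}(\cdot)$ and $x_{21}(\cdot)$, with arguments in $\mathbb Z[a,b,(1-ab)^{-1}]$. These symbols satisfy [20, III.5.11]
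$$\langle a,b\rangle=-\langle b,a\rangle,\qquad \langle a,b\rangle+\langle a,c\rangle=\langle a,b+c-abc\rangle,\qquad \langle a,bc\rangle=\langle ab,c\rangle+\langle ac,b\rangle .$$
Iterating the third relation gives
$$\langle a,b_1\cdots b_k\rangle=\sum_i\Big\langle a\prod_{j\ne i}b_j,\ b_i\Big\rangle. \tag{1}$$

**(K3)** If $I$ is a nilpotent ideal, the kernel of $K_2(O)\to K_2(O/I)$ is generated by the symbols $\langle a,b\rangle$ with $a\in I$ and $b\in O$ [20, III.5.7.1 and III.5.11.1].

**(K4)** For $\mathbb C$-algebras there is a natural homomorphism $\operatorname{dlog}\colon K_2(O)\to\Omega^2_{O/\mathbb C}$ with
$$\operatorname{dlog}\{f,g\}=\frac{df\wedge dg}{fg},\qquad \operatorname{dlog}\langle a,b\rangle=\pm\frac{da\wedge db}{1-ab}.$$
The sign is fixed by conventions. The map is the normalised Dennis trace followed by $HH_2\to\Omega^2$; see [12, §§1.3, 8.4]. The second formula follows from the first in the universal case $\mathbb C[a,b,(1-ab)^{-1}]$, because $\langle a,b\rangle=\pm\{a,1-ab\}$ once $a$ is inverted.

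**(K5)** If $O$ is a finite tensor product over $\mathbb C$ of one-variable rings $\mathbb C[X][1/f(X)]$, then $\det\colon K_1(O)\to O^\times$ is an isomorphism.

To see this, suppose inductively that $K_0(O)=\mathbb Z$ and $K_1(O)=O^\times$, and let $O'=O[X][1/f]$. Homotopy invariance and localisation for regular rings [20, V.6] give an exact sequence
$$K_1(O)\to K_1(O')\to\bigoplus_{f(\zeta)=0}K_0(O)\to K_0(O)\to K_0(O')\to0 .$$
The units $X-\zeta$ map to a basis of the direct sum, so both properties pass to $O'$.

**(K6)** (Bass.) Over a Noetherian ring, a stably free module whose rank exceeds the Krull dimension is free [20, I.1.3].

## 3. Counter machines and closed forms

By Minsky's theorem [14], there is a deterministic two-counter machine that halts from the counter values $(2^n,0)$ if and only if $n\in H$. Call its counters $x,y$ and its states $0,\dots,q$. State $1$ is initial and state $0$ is halting. Each state $i\geq1$ carries one instruction, concerning a counter $\xi\in\{x,y\}$, of one of two kinds:

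- increase $\xi$ and go to state $j$;
- if $\xi>0$, decrease $\xi$ and go to state $j$, and otherwise go to state $j'$.

Let $e_1,\dots,e_q$ be the standard basis of $\mathbb Z[x,y,t]^q$, and put $e_0=0$. Represent state $i$ with counter values $(a,b)$ by $x^ay^be_i$. The variable $t$ will record time. Attach two vectors to each branch $k$ of an instruction:

| Branch | $\ell_k$ | $w_k$ |
|---|---|---|
| increase | $e_i$ | $e_i-t\xi e_j$ |
| decrease | $\xi e_i$ | $\xi e_i-te_j$ |
| counter is zero | $e_i$ | $e_i-te_{j'}$ |

Call a branch of the third kind a *zero branch*. A family of functions $(f_k)$ is *admissible* if $\partial_\xi f_k=0$ whenever $k$ is a zero branch for the counter $\xi$. Put
$$c_n=x^{2^n}e_1,\qquad V=\mathbb C\{x,y,t\}^q,\qquad W=\Big\{\sum_kf_kw_k:\ f_k\in\mathbb C\{x,y,t\}\text{ admissible}\Big\}.$$
Thus $W$ is a $\mathbb C$-subspace of $V$.

**Lemma 1.** If $n\in H$, then $c_n=\sum f_kw_k$ with admissible $f_k\in\mathbb Z[x,y,t]$. If $n\notin H$, then $c_n\notin W$.

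*Proof.* Define a linear operator $\tau$ on $\mathbb C[[x,y,t]]^q$ term by term: it performs one step of the machine and multiplies by $t$. This is well defined because each configuration has finitely many predecessors. For admissible power series $f_k$ we have
$$(1-\tau)\sum f_k\ell_k=\sum f_kw_k.$$
Since $\tau$ raises the order in $t$, the equation $(1-\tau)\varphi=c_n$ has the unique solution $\varphi=\sum_{i\ge0}\tau^ic_n$.

If $n\in H$, then $\varphi$ is a finite sum of monomial vectors. Each is a permitted monomial multiple of some $\ell_k$, which proves the first assertion.

Suppose that $n\notin H$ and $c_n\in W$. Since $h(0)=1$, we can expand elements of $V$ as power series, and uniqueness gives $\varphi\in V$. The computation never stops, so the sum of the coordinates of $\varphi$ has the form
$$\sum_{i\ge0}t^ix^{a_i}y^{b_i}\in\mathbb C[x,y][[t]].$$
Its product with some power $(h(x)h(y)h(t))^e$ is a polynomial. Setting $x=y=1$ shows that $h(t)^e/(1-t)$ is a polynomial. This contradicts $h(1)\neq0$. ∎

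We now express this membership problem by closedness of differential forms. Add a variable $z$ and put
$$B_0=\mathbb Z[x,y,t,z],\qquad B=\mathbb Z\{x,y,t,z\},\qquad \Omega_0^1=\Omega^1_{B_0/\mathbb Z},\qquad \Omega^i=\Omega^i_{B_{\mathbb C}/\mathbb C}.$$
Then $B_{\mathbb C}^q=V\otimes_{\mathbb C}\mathbb C\{z\}$.

Take an unknown 1-form $\omega_k$ for each branch, and four more unknown 1-forms $\alpha_k,\beta_k,\alpha_k',\beta_k'$ for each zero branch. For $b\in B_{\mathbb C}^q$, put $\Delta=b\,dz-\sum_kw_k\omega_k$. Consider the following list of 1-forms:

- the coordinates of $\Delta$, $x\Delta$ and $y\Delta$;
- for each zero branch $k$ for a counter $\xi$, with $\xi'$ the other counter, the six forms
$$\alpha_k,\quad\beta_k,\quad\alpha_k',\quad\beta_k',\quad\omega_k-\xi'\alpha_k-t\beta_k,\quad z\omega_k-\xi'\alpha_k'-t\beta_k'.$$

Let $m$ be the length of this list, and let $\eta$ be the column of the $m'$ unknown forms. The list equals
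$$\iota(b)\,dz-L\eta,\qquad \iota(b)=(b,xb,yb,0,\dots,0),$$
for a fixed $m\times m'$ matrix $L$ over $B_0$. We apply $d$ to vectors coordinatewise.

**Lemma 2.**

(a) If $d(\iota(b)\,dz)=d(L\eta)$ for some $\eta\in(\Omega^1)^{m'}$, then $b\in W\otimes\mathbb C\{z\}$.

(b) Let $n\in H$, $j\ge0$ and $b=(j+1)(j+2)z^jc_n$. Then $\iota(b)\,dz=L\eta+d\psi$ for some $\eta\in(\Omega^1_0)^{m'}$ and $\psi\in B_0^m$.

*Proof.* (a) All forms in the list are closed. Hence $dx\wedge\Delta=dy\wedge\Delta=0$, so $\Delta=0$. Thus $b=\sum f_kw_k$, where $f_k$ is the $dz$-coefficient of $\omega_k$.

Let $k$ be a zero branch for $\xi$, and let $g$ be the $d\xi$-coefficient of $\omega_k$. We have
$$d\omega_k=d\xi'\wedge\alpha_k+dt\wedge\beta_k,\qquad d(z\omega_k)=d\xi'\wedge\alpha'_k+dt\wedge\beta'_k.$$
Comparing coefficients of $d\xi\wedge dz$ gives
$$\partial_\xi f_k-\partial_zg=0,\qquad z(\partial_\xi f_k-\partial_zg)-g=0.$$
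So $g=0$ and $\partial_\xi f_k=0$. Expanding the $f_k$ in a $\mathbb C$-basis of $\mathbb C\{z\}$ proves (a).

(b) Take polynomials $f_k$ as in Lemma 1. Put $Z_1=(j+2)z^{j+1}$, $Z_2=(j+1)z^{j+2}$ and $\omega_k=f_k\,dZ_1$. Then $\Delta=0$ and $z\omega_k=f_k\,dZ_2$.

For $f\in\mathbb Z[\xi',t]$ and $Z\in\mathbb Z[z]$, the Leibniz rule gives
$$f\,dZ-\xi'\,d(Z\partial_{\xi'}f)-t\,d(Z\partial_tf)=d\big(Z(f-\xi'\partial_{\xi'}f-t\partial_tf)\big).$$
For each zero branch choose $\alpha_k=d(Z_1\partial_{\xi'}f_k)$ and $\beta_k=d(Z_1\partial_tf_k)$. Define $\alpha'_k,\beta'_k$ in the same way using $Z_2$. Every form in the list is then the differential of an element of $B_0$. ∎

## 4. Encoding the machine in $K_2$

Let $T$ be the quotient of $\mathbb Z[u_1,v_1,\dots,u_m,v_m]$ by the ideal generated by all monomials of degree 6 and the elements
$$u_i^4-u_iv_i^2,\qquad v_i^4-u_i^2v_i\qquad(1\le i\le m).$$
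In $T$ put
$$\varepsilon_i=u_i^5=u_i^2v_i^2=v_i^5.$$
Each $\varepsilon_i$ is annihilated by all the variables.

Let $\pi_i$ send a polynomial to the sum of its coefficients of $u_i^5$, $u_i^2v_i^2$ and $v_i^5$. This functional vanishes on the defining ideal. Indeed, the only monomial multiples of the generators in which one of these three monomials occurs are $u_i^5-u_i^2v_i^2$ and $v_i^5-u_i^2v_i^2$. We obtain additive maps $\pi_i\colon T\to\mathbb Z$ with $\pi_i(\varepsilon_k)=\delta_{ik}$.

Put $S'=B\otimes T$. For $a\in B^m$ write $[a]=\sum a_i\varepsilon_i\in S'$, and use the same notation over $\mathbb C$. Always $[a][a']=0$. Define an ideal of square zero and its quotient by
$$I=\{[La]:a\in B^{m'}\},\qquad S=S'/I.$$

**Lemma 3.** $\langle\varepsilon_i,c\rangle=0$ in $K_2(S')$ for every $c\in S'$.

*Proof.* Drop the index $i$, and put $\sigma=\langle c,\varepsilon\rangle$, $a=\langle cu^4,u\rangle$ and $b=\langle cv^4,v\rangle$. Applying (1) to the three expressions for $\varepsilon$ gives
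$$\sigma=5a,\qquad \sigma=5b,\qquad \sigma=2\langle cuv^2,u\rangle+2\langle cu^2v,v\rangle=2a+2b.$$
Hence $5\sigma=10a+10b=4\sigma$, so $\sigma=0$. ∎

Define an additive map $\Theta$ as the composite
$$K_2(S'_{\mathbb C})\xrightarrow{\ \pm\operatorname{dlog}\ }\Omega^2_{S'_{\mathbb C}/\mathbb C}\longrightarrow\Omega^2_{S'_{\mathbb C}/T_{\mathbb C}}=\Omega^2\otimes_{\mathbb C}T_{\mathbb C}\xrightarrow{(\pi_i)}(\Omega^2)^m.$$
Let $\bar c\in B_{\mathbb C}$ be the image of $c\in S'_{\mathbb C}$ on setting all $u_i,v_i$ to zero. Since the $\varepsilon_i$ annihilate these variables, (K4) gives, with the appropriate sign in the definition,
$$\Theta\langle[a],c\rangle=da\wedge d\bar c=d(a\,d\bar c)\qquad(a\in B_{\mathbb C}^m). \tag{2}$$

Let $P=\mathbb Z\{x,y,t,z,u_1,v_1,\dots,u_m,v_m\}$. The value of $h$ at a nilpotent element is a unit, so $P$ surjects onto $S'$. Choose polynomials $a_1,\dots,a_l$ generating $\mathfrak a=\ker(P\to S)$, and put
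$$P'=P\Big[1\Big/\prod_i h(a_i)\Big].$$
The $a_i$ have nilpotent images in $S'$. So $P\to S'$ extends to $P'$, and $P'/\mathfrak aP'=S$.

**Lemma 4.** The image of $K_2(P'_{\mathbb C})\to K_2(S'_{\mathbb C})\xrightarrow{\Theta}(\Omega^2)^m$ lies in a finite-dimensional $\mathbb C$-subspace $\mathcal U$.

*Proof.* Write $P'_{\mathbb C}=\mathbb C[Y_1,\dots,Y_k][1/F]$ with $F$ squarefree, and let $\sigma\in K_2(P'_{\mathbb C})$. Over the fraction field, $\sigma$ is an integer combination of symbols $\{f,g\}$ in which each entry is a constant or an irreducible polynomial.

The form $df\wedge dg/(fg)$ vanishes unless $f$ and $g$ are non-associate irreducibles. So its coefficients have squarefree denominators and negative degree, where the degree of a fraction is that of its numerator minus that of its denominator. Both properties are preserved under sums.

The coefficients of $\operatorname{dlog}\sigma$ also lie in $P'_{\mathbb C}$. They therefore have the form $p/F$ with $p$ a polynomial and $\deg p<\deg F$. Thus $\operatorname{dlog}K_2(P'_{\mathbb C})$ spans a finite-dimensional space. The lemma follows because $\operatorname{dlog}$ is natural and the remaining maps defining $\Theta$ are $\mathbb C$-linear. ∎

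**Proposition 5.** There is an integer $j\ge0$ with the following property. Put
$$b_n=(j+1)(j+2)z^jc_n,\qquad \nu_n=[\iota(b_n)],$$
and let $\sigma_n\in K_2(S)$ be the image of $\langle\nu_n,z\rangle\in K_2(S')$.

(a) If $n\in H$, then $\sigma_n=0$.

(b) If $n\notin H$, the image of $\sigma_n$ in $K_2(S_{\mathbb C})$ does not come from $K_2(P'_{\mathbb C})$.

*Proof.* **Choice of $j$.** Consider the $\mathbb C$-linear map
$$\Psi\colon V\otimes\mathbb C\{z\}\to(\Omega^2)^m\big/d\big(L(\Omega^1)^{m'}\big),\qquad b\mapsto d(\iota(b)\,dz).$$
Let $\mathcal Y$ be the preimage under $\Psi$ of the image of $\mathcal U$. The quotient $\mathcal Y/\ker\Psi$ is finite-dimensional, and $\ker\Psi\subseteq W\otimes\mathbb C\{z\}$ by Lemma 2(a). Hence
$$\mathcal Y\subseteq W\otimes\mathbb C\{z\}+V\otimes\mathcal E$$
for some finite-dimensional $\mathcal E\subset\mathbb C\{z\}$. Fix $j$ with $z^j\notin\mathcal E$. Applying a linear functional on $\mathbb C\{z\}$ that kills $\mathcal E$ but not $z^j$, we obtain, for every $n$,
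$$b_n\in\mathcal Y\ \Longrightarrow\ c_n\in W. \tag{3}$$

**(a)** Define $\theta\colon(\Omega_0^1)^m\to K_2(S')$ by
$$\theta\Big(\sum_{\xi\in\{x,y,t,z\}}a_\xi\,d\xi\Big)=\sum_\xi\langle[a_\xi],\xi\rangle\qquad(a_\xi\in B_0^m).$$
This map is additive, by the first two relations in (K2) and the identity $[a][a']=0$.

Suppose that $\psi$ has a nonconstant monomial $\mu$ in coordinate $i$ and zeros elsewhere. Then (1) and Lemma 3 give $\theta(d\psi)=\langle\varepsilon_i,\mu\rangle=0$. By additivity, $\theta(d\psi)=0$ for all $\psi\in B_0^m$.

If $n\in H$, Lemma 2(b) now gives $\langle\nu_n,z\rangle=\theta(L\eta)$. This is a sum of symbols whose first entries lie in $I$, so it vanishes in $K_2(S)$.

**(b)** Suppose that $\sigma_n$ comes from $K_2(P'_{\mathbb C})$. By (K3), the element $\langle\nu_n,z\rangle\in K_2(S'_{\mathbb C})$ is the sum of an element coming from $K_2(P'_{\mathbb C})$ and an integer combination of symbols $\langle[La],c\rangle$. Apply $\Theta$. By (2) and Lemma 4,
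$$d(\iota(b_n)\,dz)\in\mathcal U+d\big(L(\Omega^1)^{m'}\big).$$
So $b_n\in\mathcal Y$. By (3) and Lemma 1, $n\in H$. ∎

## 5. Projective modules

### From $K_2$ to $K_1$

Let $D=P\times_SP'$ be the ring of pairs having the same image in $S$. By flatness, $D_{\mathbb C}=P_{\mathbb C}\times_{S_{\mathbb C}}P'_{\mathbb C}$.

Since $(1-\nu_nz)^{-1}=1+\nu_nz$, the arguments in the word defining $\langle\nu_n,z\rangle$ have explicit lifts to $P$. These give a lift $\tilde\sigma_n\in\mathrm{St}(P)$ of $\sigma_n$. Its matrix $\gamma_n\in\mathrm{SL}_2(P)$ is computable from $n$ and is congruent to $1$ modulo $\mathfrak a$. Put
$$g_n=(\gamma_n,1)\in\mathrm{SL}_2(D).$$

**Lemma 6.** If $n\in H$, then $g_n\in E(D)$. If $n\notin H$, then $g_n\notin E(D_{\mathbb C})$.

*Proof.* If $n\in H$, then $\sigma_n=0$. By (K1), $\tilde\sigma_n$ is a product of conjugates of elements $x_{ik}(a)$ with $a\in\mathfrak a$. Lift the conjugating elements using the diagonal map $P\to D$, and lift $x_{ik}(a)$ to $x_{ik}((a,0))$. The resulting element of $\mathrm{St}(D)$ has matrix $(\gamma_n,1)$.

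Conversely, suppose that $g_n$ is the matrix of some $\eta\in\mathrm{St}(D_{\mathbb C})$. Its projections $\eta_0\in\mathrm{St}(P_{\mathbb C})$ and $\eta_1\in\mathrm{St}(P'_{\mathbb C})$ have the same image in $\mathrm{St}(S_{\mathbb C})$. Moreover,
$$\tilde\sigma_n\eta_0^{-1}\in K_2(P_{\mathbb C}),\qquad\eta_1\in K_2(P'_{\mathbb C}).$$
The images of these two elements in $K_2(S_{\mathbb C})$ add up to $\sigma_n$. Since $P\to S$ factors through $P'$, Proposition 5(b) gives $n\in H$. ∎

### From $K_1$ to $K_0$

Let $X_1,\dots,X_e$ consist of the variables of $P$ and $l$ new variables. Define
$$\mathbb Z\{X_1,\dots,X_e\}\to D$$
by mapping $P$ diagonally and sending the new variables to the elements $(0,a_i)$. This is allowed because $h((0,a_i))=(1,h(a_i))$ is a unit of $D$.

This map is surjective. Its image projects onto $P'$ and contains all $(0,a_i)$, so it contains $0\times\mathfrak aP'$. That ideal and the diagonal copy of $P$ together span $D$.

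Add a variable $s$ and put
$$\tilde R=\mathbb Z\{X_1,\dots,X_e\}[s]\Big[\frac1{h(s^2-s)\,h(s^3-s^2)}\Big].$$
Setting $s=0$ and $s=1$ gives two homomorphisms $\rho_0,\rho_1\colon\tilde R\to D$. Define
$$R=\{f\in\tilde R:\rho_0(f)=\rho_1(f)\}.$$

Let $d=e+4$ and $\Lambda=\mathbb Z\{X_1,\dots,X_d\}$. Map $\Lambda$ to $R$ by fixing $X_1,\dots,X_e$ and setting
$$X_{e+1}\mapsto s^2-s,\qquad X_{e+2}\mapsto s^3-s^2,\qquad X_{d-1},X_d\mapsto0.$$
The last two variables will be used in §7. Let $\bar\Lambda$ be the image of $\Lambda$. Then
$$\tilde R=\bar\Lambda+\bar\Lambda s,\qquad (s^2-s)\tilde R\subseteq\bar\Lambda.$$
It follows that $R$ is a finite $\bar\Lambda$-module, and hence a finitely generated ring. Also $\bar\Lambda\subseteq R\subseteq\tilde R$ are domains with the same fraction field. This last statement remains true after tensoring with $\mathbb C$.

*Proof of Theorem C.* For $g\in\mathrm{GL}_k(D)$, define an $R$-module
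$$M(g)=\{f\in\tilde R^k:\rho_1(f)=g\,\rho_0(f)\}.$$
This construction commutes with block sums and with $\otimes\,\mathbb C$. For $U\in\mathrm{GL}_k(\tilde R)$ we have
$$U R^k=M\big(\rho_1(U)\rho_0(U)^{-1}\big). \tag{4}$$

Suppose that $g$ is a product of elementary matrices. Replace each off-diagonal entry $a$ in these factors by $s\tilde a$, where $\tilde a\in\mathbb Z\{X_1,\dots,X_e\}$ lifts $a$. This gives $U$ with $\rho_0(U)=1$ and $\rho_1(U)=g$. By (4), $M(g)$ is free.

Fix $r>\dim R$ with $r\ge2$. Regard $g_n$ as an element of $\mathrm{SL}_r(D)$, and put $M_n=M(g_n)$. Whitehead's formula writes $g_n\oplus g_n^{-1}$ explicitly as a product of elementary matrices. Equality in $D$ is decidable, so lifts can be found by search. We can therefore compute $U_n\in\mathrm{GL}_{2r}(\tilde R)$ with
$$M_n\oplus M(g_n^{-1})=U_nR^{2r}.$$
Thus $M_n$ is projective, spans $\tilde R^r$ over $\tilde R$, and has rank $r$. The computable idempotent
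$$p_n=U_n^{-1}(1_r\oplus0_r)U_n$$
preserves $R^{2r}$, so its entries lie in $R$. Its image is isomorphic to $M_n$.

If $n\in H$, then $g_n\oplus1_k$ is a product of elementary matrices for some $k$, by Lemma 6. So $M_n\oplus R^k$ is free, and $M_n$ is free by (K6).

Conversely, suppose that $M_{n,\mathbb C}\oplus R_{\mathbb C}^k$ is free. A basis has $r+k$ elements and spans $\tilde R_{\mathbb C}^{r+k}$. It therefore forms the columns of a matrix $U\in\mathrm{GL}_{r+k}(\tilde R_{\mathbb C})$, and
$$g_n\oplus1_k=\rho_1(U)\rho_0(U)^{-1}.$$
By (K5), the class of $U$ in $K_1(\tilde R_{\mathbb C})$ is that of the unit $\det U$. So the class of $g_n$ in $K_1(D_{\mathbb C})$ is that of
$$\rho_1(\det U)/\rho_0(\det U)=\det g_n=1.$$
Lemma 6 gives $n\in H$. ∎

We add an index $*$, with $p_*=1_r\oplus0_r$ and $M_*=R^r$. The applications need two more facts.

**Lemma 7.** For $n\in\mathbb N\cup\{*\}$, one can compute a matrix $A_n$ over $\mathbb Z[X_1,\dots,X_d]$, of size independent of $n$, whose cokernel over $\Lambda$ is isomorphic to $M_n$.

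*Proof.* Fix a finite presentation of the $\Lambda$-module $R^{2r}$. We have $M_n\cong R^{2r}/(1-p_n)R^{2r}$. For each generator $v$, add the relation $(1-p_n)v=0$. An expression for this vector in the generators can be found by search, since equality in $\tilde R$ is decidable. Finally, clear denominators, which are units of $\Lambda$. ∎

An additive bijection $\varphi$ of modules is *semilinear* over a ring $O$ if $\varphi(av)=\alpha(a)\varphi(v)$ for some ring automorphism $\alpha$ of $O$.

**Lemma 8.** Suppose that there is a semilinear bijection $M_n\to M_*$ over $\bar\Lambda$, or a semilinear bijection $M_{n,\mathbb C}\to M_{*,\mathbb C}$ over $\bar\Lambda_{\mathbb C}$. Then $n\in H$.

*Proof.* We treat the first case; the second is identical. Extend $\alpha$ to the common fraction field $K$ of $\bar\Lambda$ and $R$, and extend $\varphi$ to the associated $K$-vector spaces.

Every nonzero finitely generated projective $R$-module $M$ satisfies
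$$\{a\in K:aM\subseteq M\}=R,$$
as one checks after localising at maximal ideals. Hence $\alpha(R)=R$, and $\varphi$ is semilinear over $R$. The preimage of a basis of $M_*$ is then a basis of $M_n$. Theorem C gives $n\in H$. ∎

## 6. Metabelian groups: proof of Theorem A

Let $Q\le\bar\Lambda^\times$ be generated by the images of $1+X_i$ and $1+X_i+X_i^2$ for $1\le i\le d$. The natural map $\mathbb ZQ\to\bar\Lambda$ is surjective. Define the metabelian groups
$$G_n=M_n\rtimes Q\qquad(n\in\mathbb N\cup\{*\}).$$

**Finite presentations.** For a homomorphism $\chi\colon Q\to\mathbb R$, let $Q_\chi$ be the monoid on which $\chi\ge0$. We use the theorem of Bieri–Strebel [7, Theorem A]: if $M$ is a finitely generated $\mathbb ZQ$-module which, for each $\chi\ne0$, is finitely generated over $\mathbb ZQ_\chi$ or over $\mathbb ZQ_{-\chi}$, then $M\rtimes Q$ is finitely presented.

Given $\chi\neq0$, choose $i$ such that $\chi$ does not vanish on both $a=1+X_i$ and $b=1+X_i+X_i^2$. In $\bar\Lambda$ we have
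$$1-a+a^2-b=0.$$
Among the four values $0,\chi(a),2\chi(a),\chi(b)$, either the minimum or the maximum occurs exactly once. Replacing $\chi$ by $-\chi$ if necessary, assume it is the minimum.

Dividing the relation by the corresponding term gives $1=\lambda$ in $\bar\Lambda$, where $\lambda$ is an integer combination of elements of $Q$ on which $\chi>0$. For $g\in Q$ and large $k$, the element $g=g\lambda^k$ lies in the image of $\mathbb ZQ_\chi$. So $\mathbb ZQ_\chi\to\bar\Lambda$ is surjective. The criterion therefore applies to every finite $\bar\Lambda$-module.

Let $r_0$ be the number of rows of $A_n$. Fix a finite presentation of $\bar\Lambda^{r_0}\rtimes Q$ on the standard basis vectors and the given generators of $Q$. The columns of $A_n$ can be written effectively as words in these generators. Their normal closure is the submodule they generate. Adding them as relators gives a computable finite presentation of $G_n$.

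**Isomorphisms.** If $n\in H$, then $M_n\cong M_*$, so $G_n\cong G_*$.

For the converse, note that $M_n$ is torsion-free over $\bar\Lambda$. So no nontrivial element of $Q$ fixes a nonzero vector. The derived subgroup of $G_n$ is a nonzero subgroup of $M_n$, and its centraliser is therefore exactly $M_n$. The same holds for $G_*$.

An isomorphism $G_n\to G_*$ thus induces an additive bijection $\varphi\colon M_n\to M_*$ and an automorphism $\alpha$ of $Q$ with $\varphi(gv)=\alpha(g)\varphi(v)$. The extension of $\alpha$ to $\mathbb ZQ$ preserves the common annihilator of the two modules, which is $\ker(\mathbb ZQ\to\bar\Lambda)$. Hence $\varphi$ is semilinear over $\bar\Lambda$, and Lemma 8 gives $n\in H$.

**The affine embedding.** Send $X_1,\dots,X_e,s$ to algebraically independent real numbers greater than $1$. This embeds the fraction field $K$ of $R$ in $\mathbb R$, and it embeds $Q$ in $\mathbb R_{>0}$. Since $\mathbb R$ has infinite dimension over $K$, the space $K^r\supseteq M_n$ embeds $K$-linearly in $\mathbb R$. So $G_n$ embeds in $\mathbb R\rtimes\mathbb R_{>0}$.

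**Finite quotients.** The image of $M_n$ in a finite quotient of $G_n$ is a finite $\bar\Lambda$-module. Its annihilator $J$ has finite index in $\bar\Lambda$, and the quotient map factors through $(M_n/JM_n)\rtimes Q$. The module $M_n/JM_n$ is projective of constant rank $r$ over the finite ring $R/JR$, so it is free. Hence, for each such $J$, the isomorphism type of $(M_n/JM_n)\rtimes Q$ is independent of $n\in\mathbb N\cup\{*\}$. ∎

## 7. Varieties and rings

We need a classical lemma of Fitting. Call matrices $A,A'$ *equivalent* if $A'=UAU'$ with $U,U'$ invertible.

**Lemma 9.** Let $A,A'$ be $a\times b$ matrices over a ring $O$ with isomorphic cokernels. Form $A\oplus1_a$ and $A'\oplus1_a$, and append $a+b$ zero columns to each. The resulting matrices are equivalent.

*Proof.* If $p,p'\colon O^k\to M$ are surjections, then each factors through the other. Block elementary automorphisms of $O^{2k}$ therefore carry $(p,0)$ to $(p,p')$ and then to $(0,p')$. A swap carries this to $(p',0)$.

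Apply this to the two cokernel maps. We obtain $U\in\mathrm{GL}_{2a}(O)$ such that $U(A\oplus1_a)$ and $A'\oplus1_a$ have the same image. Apply it again to these two surjections onto their common image. ∎

*Proof of Theorem B.* Enlarge the matrices of Lemma 7 as in Lemma 9, keeping the names $A_n$. They have a fixed size $r_0\times r_1$ and unchanged cokernels. If $n\in H$, then $A_n$ and $A_*$ are equivalent over $\Lambda$.

Take columns $\lambda,\mu$ of $r_0$ and $r_1$ new variables. For $n\in\mathbb N\cup\{*\}$, put
$$f_n=\lambda^{\mathsf T}A_n\mu,\qquad F_n=h(f_n)\prod_{i=1}^dh(X_i),$$
$$O_n=\mathbb Z[X,\lambda,\mu][1/F_n]=\Lambda[\lambda,\mu][1/h(f_n)].$$
The number of variables is $N=d+r_0+r_1$. If $n\in H$, an invertible $\Lambda$-linear change of $\lambda$ and $\mu$ carries $f_n$ to $f_*$. This proves part 1.

An isomorphism over a field of characteristic zero is defined over a finitely generated subfield, which embeds in $\mathbb C$. For part 2 it therefore suffices to assume $O_{n,\mathbb C}\cong O_{*,\mathbb C}$ and deduce $n\in H$. We do this by recovering the module from the ring. In the first three steps write $O,f,A$ for $O_{n,\mathbb C},f_n,A_n$, allowing $n=*$.

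**Step 1: the subring generated by units.** Let $\zeta$ be a root of $h$. The polynomial $f-\zeta$ has degree one in $\lambda$, and its value at $\lambda=0$ is the nonzero constant $-\zeta$. So it is irreducible.

By unique factorisation, $O^\times$ is generated by $\mathbb C^\times$ and the elements $X_i-\zeta$ and $f-\zeta$. The subring of $O$ generated by its units is therefore
$$O^u=\Lambda_{\mathbb C}[f,1/h(f)].$$

**Step 2: the critical locus.** The module $\Omega^1_{O/O^u}$ has the $r_0+r_1$ generators $d\lambda_i,d\mu_k$ and the single relation $df=0$. Its Fitting ideal $J$ of index $r_0+r_1-1$ is generated by the entries of $A\mu$ and $A^{\mathsf T}\lambda$. Since $f\in J$ and $h(0)=1$,
$$O/J=\operatorname{Sym}_{\Lambda_{\mathbb C}}(\mathcal N),\qquad \mathcal N=\operatorname{coker}A\oplus\operatorname{coker}A^{\mathsf T},$$
with cokernels taken over $\Lambda_{\mathbb C}$. The image of $O^u$ in $O/J$ is $\Lambda_{\mathbb C}$.

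**Step 3: the torsion submodule.** The module $\operatorname{coker}A=M_{n,\mathbb C}$ is killed by $X_{d-1}$ and $X_d$. We claim that $\operatorname{coker}A^{\mathsf T}$ is torsion-free.

Suppose that $av=A^{\mathsf T}u$, where $u,v$ are vectors over $\Lambda_{\mathbb C}$ and $0\ne a\in\Lambda_{\mathbb C}$. For $i=d-1,d$, choose a matrix $C_i$ with $AC_i=X_i\,1_{r_0}$. Then
$$X_iu=C_i^{\mathsf T}A^{\mathsf T}u=aC_i^{\mathsf T}v.$$
The ring $\Lambda_{\mathbb C}$ is factorial and $X_{d-1},X_d$ are coprime, so $a$ divides $u$. Hence $v=A^{\mathsf T}(u/a)$, which proves the claim. Thus $M_{n,\mathbb C}$ is the torsion submodule of $\mathcal N$.

**Step 4: conclusion.** The subring $O^u$ and the ideal $J$ are intrinsic. The given isomorphism therefore induces an isomorphism
$$\Phi\colon\operatorname{Sym}(\mathcal N_n)\to\operatorname{Sym}(\mathcal N_*)$$
that restricts to an automorphism $\alpha$ of $\Lambda_{\mathbb C}$.

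For any module $\mathcal N$ we have
$$\Omega^1_{\operatorname{Sym}(\mathcal N)/\Lambda_{\mathbb C}}=\operatorname{Sym}(\mathcal N)\otimes_{\Lambda_{\mathbb C}}\mathcal N.$$
Base change along any $\Lambda_{\mathbb C}$-algebra map $\operatorname{Sym}(\mathcal N)\to\Lambda_{\mathbb C}$ turns this into $\mathcal N$. Use the augmentation $\epsilon$ for $\mathcal N_*$ and the map $\alpha^{-1}\epsilon\Phi$ for $\mathcal N_n$. Then $\Phi$ induces an $\alpha$-semilinear bijection $\mathcal N_n\to\mathcal N_*$.

By Step 3, this restricts to an $\alpha$-semilinear bijection $M_{n,\mathbb C}\to M_{*,\mathbb C}$. The automorphism $\alpha$ preserves the common annihilator of these modules, so it descends to $\bar\Lambda_{\mathbb C}$. Lemma 8 gives $n\in H$. ∎

*Proof of Corollary D.* Take $H$ non-recursive. The ring $\Lambda$ is the quotient of $O=\mathbb Z[X_0,\dots,X_d]$ by $X_0\prod_{i=1}^d h(X_i)-1$. Lemma 7 therefore gives computable presentations of the $M_n$ over $O$, of fixed size. By Theorem C and Lemma 8, $M_n\cong M_*$ over $O$ if and only if $n\in H$.

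Enlarge these presentation matrices as in Lemma 9, call them $A_n'$, and put
$$Y_n=\begin{pmatrix}1&A_n'\\0&1\end{pmatrix}.$$
If $n\in H$, then $A'_n$ and $A'_*$ are equivalent, so $Y_n$ and $Y_*$ are conjugate. Conversely, $\operatorname{coker}(Y_n-1)$ is the direct sum of the torsion module $M_n$ and a free module. So conjugacy implies $M_n\cong M_*$.

The same arguments apply over $\mathbb Q$, using the complex case of Lemma 8. ∎
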